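\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RCD}{\mathrm{RCD}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp estimates of the heat kernel under a Ricci bound]{Sharp estimates of the heat kernel under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the $\varepsilon$ from the Gaussian exponent in the Li--Yau estimates, on manifolds with nonnegative Ricci curvature and on $\RCD(0,N)$ spaces. If $x$ and $y$ lie inside a minimizing geodesic, the heat kernel is comparable with $V(x,\sqrt t)^{-1}\exp(-d(x,y)^2/4t)$ for every $t>0$. The constants depend only on the dimension and on the relative distance to the ends of the geodesic. This covers all but an arbitrarily small proportion of pairs of points. For arbitrary pairs we determine the optimal polynomial corrections. We also obtain the leading term of the off-diagonal Minakshisundaram--Pleijel expansion on every $\RCD(K,N)$ space.
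\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d,\m)$ be a complete $N$-dimensional Riemannian manifold with nonnegative Ricci curvature or, more generally, an $\RCD(0,N)$ space with $1<N<\infty$. The latter class contains limits of such manifolds, convex domains with the Neumann condition, and half-lines carrying a Bessel process. We write $p(t,x,y)$ for the kernel of $P_t=e^{t\Delta}$, $V(x,r)$ for the measure of the ball $B(x,r)$, and $d=d(x,y)$. The estimate of Li and Yau \cite{LY}, extended to $\RCD$ spaces in \cite{JLZ}, states that for $0<\varepsilon\le1$
\begin{equation}\label{LY}
\frac{c_{N,\varepsilon}}{V(x,\sqrt t)}\exp\Big(-\frac{d^2}{(4-\varepsilon)t}\Big)\le p(t,x,y)\le \frac{C_{N,\varepsilon}}{V(x,\sqrt t)}\exp\Big(-\frac{d^2}{(4+\varepsilon)t}\Big).
\end{equation}
The ratio of the two sides grows exponentially in $d^2/t$. We want to describe $p$ with the exact factor $e^{-d^2/4t}$. The answer depends on how far a shortest path from $x$ to $y$ can be prolonged. Throughout, a geodesic is an isometric embedding of an interval. We call the pair $(x,y)$ \emph{$(a,b)$-extendable} if there is a geodesic $\gamma:[-a,d+b]\to X$ with $\gamma(0)=x$ and $\gamma(d)=y$. Every pair is $(0,0)$-extendable. Our main result is the following.

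\begin{theorem}\label{thm:main}
Let $(x,y)$ be $(a,b)$-extendable with $0\le a,b\le d$, and let $x_*$ be a midpoint of $x$ and $y$. For every $t>0$ we have
\begin{equation}\label{main}
\frac{c}{V(x_*,\sqrt t)}\le e^{d^2/4t}\,p(t,x,y)\le C\bigg(\frac{\lambda_a}{V(x,\lambda_a\sqrt t)}\,\frac{\lambda_b}{V(y,\lambda_b\sqrt t)}\bigg)^{1/2},\qquad \lambda_a=\sqrt{\frac{t+ad}{t+d^2}},
\end{equation}
where $c,C>0$ depend only on $N$. If $(x,y)$ is $(\delta d,\delta d)$-extendable for some $\delta\in(0,1]$, then
\begin{equation}\label{exact}
p(t,x,y)\stackrel{N,\delta}{\approx}\frac{1}{V(x,\sqrt t)}\exp\Big(-\frac{d^2}{4t}\Big),\qquad t>0.
\end{equation}
\end{theorem}

The symbol $\approx$ means that the ratio of the two sides lies between two positive constants, which depend only on the parameters written above it. No lower bound on volume and no upper bound on curvature is assumed. The hypothesis of \eqref{exact} is satisfied by most pairs, at every scale.

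\begin{corollary}\label{cor:most}
Let $o\in X$, $R>0$ and $0<\delta<1/2$. Among the pairs with $d(o,x)\le R$ and $d(x,y)\le R$, those which are not $(\delta d,\delta d)$-extendable have measure at most $C_N\delta V(o,R)^2$. For all the others \eqref{exact} holds for every $t>0$.
\end{corollary}

For arbitrary pairs we obtain the best possible form of \eqref{LY}.

\begin{theorem}\label{thm:powers}
For all $x,y\in X$ and $t>0$ we have
\begin{equation}\label{powers}
c_N\Big(1+\frac{d^2}{t}\Big)^{-\frac{N-1}{4}}\le V(x,\sqrt t)\,e^{d^2/4t}\,p(t,x,y)\le C_N\Big(1+\frac{d^2}{t}\Big)^{\frac{3(N-1)}{4}}.
\end{equation}
Neither power can be improved, even for smooth manifolds of any given dimension $N\ge2$.
\end{theorem}

Far from the ends of a geodesic, \eqref{exact} becomes an asymptotic formula which is uniform in time.

\begin{theorem}\label{thm:asym}
If $(x,y)$ is $(L,L)$-extendable with $L\ge d$, then for every $t>0$
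\[
\bigg|\frac{p(t,x,y)}{p(t,x,x)\,e^{-d^2/4t}}-1\bigg|\le C_N\sqrt{d/L}.
\]
\end{theorem}

These estimates also hold on $\RCD(K,N)$ spaces with $K<0$, for bounded times and distances (Section \ref{sec:K}). They allow us to identify the short-time limit. On an $\RCD(K,N)$ space there is an integer $n$ such that the density $\vartheta(x)=\lim_{r\to0}V(x,r)/(\omega_nr^n)$ exists in $(0,\infty)$ for almost every $x$ \cite{BS,AHT}. Here $\omega_n$ is the volume of the unit ball of $\R^n$. Let $c_\delta(y)$ be the point at distance $\delta d(x,y)$ from $x$ on the geodesic from $x$ to $y$. Let $J_\delta(x,\cdot)$ be the Jacobian of the map $c_\delta$ with respect to $\m$ (see Section \ref{sec:limit}).

\begin{theorem}\label{thm:limit}
Let $X$ be an $\RCD(K,N)$ space, $K\in\R$. For almost every $x$, the functions $\delta^{-n}J_\delta(x,\cdot)$ converge as $\delta\to0$ to a positive finite function $J(x,\cdot)$, and
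\[
\lim_{t\to0}\,(4\pi t)^{n/2}e^{d(x,\cdot)^2/4t}\,p(t,x,\cdot)=\frac{\sqrt{J(x,\cdot)}}{\vartheta(x)}.
\]
Both limits hold in measure on bounded sets.
\end{theorem}

On a smooth manifold $\vartheta=1$ and $1/J$ is the Jacobian of the exponential map, so this is the classical formula of Minakshisundaram and Pleijel \cite{MP}.

Our starting point is the paper of Bogus and Ma{\l}ecki \cite{BM}. They found two-sided bounds with the same exponential term for the Bessel process killed at a positive level, and they pointed out that the general results on manifolds lack this property. Such bounds are known for hyperbolic spaces \cite{DM}, certain asymptotically hyperbolic manifolds \cite{CH}, Euclidean balls \cite{MS} and spheres \cite{NSS}. The proofs use explicit formulas or a rigid geometric structure. Molchanov's method \cite{Mol} applies to all smooth manifolds (see \cite{NS,CNO} for recent results), but only locally, and its constants depend on the metric. We show in Section \ref{sec:sharp} that the right-hand side of \eqref{main} reproduces the estimates of both \cite{BM} and \cite{NSS}.

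Under a Ricci bound alone, the known estimates with the factor $e^{-d^2/4t}$ do not match each other. The upper bound in \eqref{main} with $a=b=0$ is due to Sikora \cite{Sik}, and the upper bound in \eqref{powers} is a consequence of it. Lower bounds by a multiple of $t^{-N/2}e^{-d^2/4t}$ and by $e^{-d^2/4t}/\m(X)$ are given in \cite{CY} and \cite{Wang}. Neither has the right order when the space is collapsed at the scale $\sqrt t$ and its diameter is much larger. The Harnack inequality of \cite{LY} gives the lower bound in \eqref{powers} with the power $-(N-1)/2$ (compare \cite{Xu}). As far as we know, the lower bounds in \eqref{main} and \eqref{powers}, the estimate \eqref{exact}, and Theorems \ref{thm:asym} and \ref{thm:limit} are new.

The results also bear on the structure of nonsmooth spaces. There the short-time asymptotics of $p$ was known on the diagonal \cite{AHT}, while off the diagonal \eqref{LY} gives the limit of $t\log p$. Our argument yields short proofs of two known facts. Small balls inside a geodesic have comparable volumes \cite{CN,Deng}, and geodesics do not branch \cite{Deng}.

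The method is to average three inequalities in which the constant $1/4$ is exact: the Li--Yau Harnack inequality, the logarithmic Harnack inequality \cite{BGL,Wang}, and the exponentially weighted estimates of Davies \cite{Dav}. The averaging is done by Jensen's inequality, against heat kernels centred on the geodesic. The use of the wave equation is taken from \cite{Sik}, and the application of the heat flow to the distances from the two ends of a geodesic is taken from \cite{CN}. The proof of Theorem \ref{thm:limit} is related to the expansion of the entropic transport cost studied in \cite{ADPZ,EMR}.

We do not obtain matching bounds for all pairs of points. The two sides of \eqref{main} differ near the cut locus, and Section \ref{sec:sharp} shows that this is unavoidable for estimates in terms of $a$, $b$ and volumes of balls. We also do not know whether the convergence in Theorem \ref{thm:limit} holds almost everywhere.

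Section \ref{sec:prelim} collects the tools. Section \ref{sec:inside} contains the lower bound and the estimates inside a geodesic. In Section \ref{sec:all} we treat arbitrary pairs and prove Theorems \ref{thm:main} and \ref{thm:powers} and Corollary \ref{cor:most}. Section \ref{sec:asym} is devoted to Theorems \ref{thm:asym} and \ref{thm:limit}, and Section \ref{sec:K} to negative curvature bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Until Section \ref{sec:K}, $X$ is an $\RCD(0,N)$ space and $\m$ has full support. Such a space is proper and geodesic, and its heat kernel is positive, continuous, symmetric and of total mass one. Unless stated otherwise, the constants $c,C$ and those implicit in $\approx$ depend only on $N$. Integrals are taken with respect to $\m$, and $p_t^x=p(t,x,\cdot)$. For a probability density $\rho$ and a positive function $f$ we put
\[
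\Ent(\rho)=\int\rho\log\rho,\qquad H(\rho|f)=\int\rho\log\frac\rho f .
\]
Jensen's inequality gives
\begin{equation}\label{jensen}
H(\rho|f)\ge-\log\int f .
\end{equation}
By \eqref{LY}, logarithms of heat kernels grow at most quadratically, so their integrals against heat kernels converge absolutely.

\subsection{Volume of balls}
We use two results from \cite{St}. The Bishop--Gromov inequality says that
\begin{equation}\label{BG}
V(x,R)\le (R/r)^NV(x,r),\qquad 0<r\le R.
\end{equation}
For a compact set $A$, a point $x$ and $\sigma\in(0,1]$, let $A_\sigma$ be the set of points which lie on a geodesic from $x$ to some $y\in A$ at distance $\sigma d(x,y)$ from $x$. Then
\begin{equation}\label{MCP}
\m(A_\sigma)\ge\sigma^N\m(A).
\end{equation}
If there is a point $y$ with $d(x,y)=R$, then
\begin{equation}\label{linear}
V(x,r)\le C\,\frac rR\,V(x,R),\qquad 0<r\le 2R.
\end{equation}
Indeed, for $r\le R/2$ the ball $B(x,r)$ lies in $B(y,R+r)\setminus B(y,R-r)$. By \eqref{BG} this set has measure at most $(2Nr/R)V(y,2R)$. For $r>R/2$ one uses \eqref{BG} directly.

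\subsection{Heat kernel}
We use \eqref{LY} with $\varepsilon=1$ and the following three inequalities. The first is the Harnack inequality \cite{LY,Jiang}
\begin{equation}\label{harnack}
p(t,z,x)\le \Big(\frac{t+s}{t}\Big)^{N/2}p(t+s,z,y)\,e^{d(x,y)^2/4s},\qquad s,t>0.
\end{equation}
The second is the logarithmic Harnack inequality \cite{BGL,Wang,AGS}. By \eqref{jensen} and duality it has two equivalent forms,
\begin{equation}\label{logH}
H(p_t^x|p_t^y)\le\frac{d(x,y)^2}{4t},\qquad P_t(\log f)(x)\le\log P_tf(y)+\frac{d(x,y)^2}{4t}\quad(f>0).
\end{equation}
The third is the Laplacian comparison $\Delta d(o,\cdot)^2\le 2N$, valid in the weak sense \cite{Gigli}. It gives (see also \cite{EKS})
\begin{equation}\label{moment}
\int d(o,\cdot)^2\,p_t^x\le d(o,x)^2+2Nt.
\end{equation}
From \eqref{LY} and \eqref{moment} we get
\begin{equation}\label{entropy}
\big|\Ent(p_t^x)+\log V(x,\sqrt t)\big|\le C.
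\end{equation}
Take logarithms in \eqref{harnack}, integrate in $y$ against $p_s^{x_1}$ and use \eqref{moment}. For all $z,x,x_1$ this yields
\begin{equation}\label{avH}
\log p(t,z,x)\le\int p_s^{x_1}\log p_{t+s}^z+\frac{d(x,x_1)^2}{4s}+C,\qquad 0<s\le 5t.
\end{equation}

The wave equation on $X$ has propagation speed one, because this is equivalent to the Davies--Gaffney inequality \cite{Sik}. Moreover
\[
P_T=(\pi T)^{-1/2}\int_0^\infty e^{-s^2/4T}\cos(s\sqrt{-\Delta})\,ds.
\]
Let $f,g\in L^2$, and let $r$ be any real number not exceeding the distance between their supports. Then $\int gP_Tf\le\|f\|_2\|g\|_2(\pi T)^{-1/2}\int_r^\infty e^{-s^2/4T}ds$. Since $-s^2/4T\le k^2T-ks$, we obtain
\begin{equation}\label{wave}
\int g\,P_Tf\le\frac{e^{k^2T-kr}}{k\sqrt{\pi T}}\,\|f\|_2\|g\|_2,\qquad k>0.
\end{equation}

\subsection{Barriers along a geodesic}\label{sec:barrier}
Let $D>0$ and let $\gamma:[-L_-,L_+]\to X$ be a geodesic with $L_\pm\ge2D$. For $o\in X$, let $\psi_o=d(o,\cdot)$ outside $B(o,D)$ and $\psi_o=(d(o,\cdot)^2+D^2)/(2D)$ inside this ball. We put
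\[
\beta^+=\psi_{\gamma(-L_-)}-L_-,\qquad \beta^-=L_+-\psi_{\gamma(L_+)}.
\]

\begin{lemma}\label{lem:barrier}
We have $\beta^-\le\beta^+$ on $X$, and $\beta^\pm(\gamma(s))=s$ for $|s|\le D$. Moreover, for $k,t>0$,
\begin{gather}
P_t\big(e^{\pm k\beta^\pm}\big)\le\exp\big(\pm k\beta^\pm+k^2t+Nkt/D\big),\label{expb}\\
|P_t\beta^\pm(\gamma(s))-s|\le Nt/D,\qquad |s|\le D.\label{meanb}
\end{gather}
\end{lemma}

\begin{proof}
The first two claims follow from the definition, the bound $\psi_o\ge d(o,\cdot)$ and the triangle inequality. The function $\psi_o$ is $1$-Lipschitz. It has the form $G(d(o,\cdot)^2)$, where $G$ is concave and $C^{1,1}$ with $0<G'\le1/(2D)$. Hence $\Delta\psi_o\le N/D$ and $\Delta e^{k\psi_o}\le(k^2+Nk/D)e^{k\psi_o}$ in the weak sense. A positive supersolution dominates the heat semigroup, by the maximum principle on balls and exhaustion. This gives \eqref{expb}.

Apply Jensen's inequality to \eqref{expb} and let $k\to0$. We get $P_t\beta^+\le\beta^++Nt/D$ and $P_t\beta^-\ge\beta^--Nt/D$. Together with $\beta^-\le\beta^+$ this proves \eqref{meanb}.
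\end{proof}

Reversing the orientation of $\gamma$ replaces $\beta^\pm$ by $-\beta^\mp$.

\section{Estimates inside a geodesic}\label{sec:inside}

We start with the lower bound in \eqref{main}. It needs no extension, since the midpoint is always an inner point of a geodesic.

\begin{proposition}\label{prop:lower}
If $x_*$ is a midpoint of $x$ and $y$, then for every $t>0$
\[
p(t,x,y)\ge\exp\Big(\Ent\big(p_{t/2}^{x_*}\big)-\frac{d^2}{4t}\Big)\ge\frac{c}{V(x_*,\sqrt t)}\,e^{-d^2/4t}.
\]
\end{proposition}

\begin{proof}
Let $\rho=p_{t/2}^{x_*}$. The Chapman--Kolmogorov equation and \eqref{jensen} give
\[
\log p(t,x,y)\ge-H\big(\rho\,\big|\,p_{t/2}^xp_{t/2}^y\big)=\Ent(\rho)-H(\rho|p^x_{t/2})-H(\rho|p^y_{t/2}).
\]
By \eqref{logH}, each of the last two terms is at most $d^2/8t$. It remains to use \eqref{entropy}.
\end{proof}

The next proposition is an upper bound in which only one of the two points has to lie on the geodesic. We keep the notation of Section \ref{sec:barrier}.

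\begin{proposition}\label{prop:point}
Let $k,t>0$, and suppose that $s$ and $s-2kt$ belong to $[-D,D]$. Then for every $z\in X$
\[
p(t,\gamma(s),z)\le\frac{C}{V(\gamma(s-2kt),\sqrt t)}\exp\big(k^2t-k(\beta^-(z)-s)\big).
\]
\end{proposition}

\begin{proof}
Put $x_1=\gamma(s-2kt)$ and $\rho=p_t^{x_1}$. By \eqref{avH},
\[
\log p(t,z,\gamma(s))\le\int\rho\log p^z_{2t}+k^2t+C.
\]
We apply \eqref{jensen} to $f=p_{2t}^ze^{-k\beta^-}$ and then use Lemma \ref{lem:barrier}:
\begin{align*}
\int\rho\log p_{2t}^z&\le\Ent(\rho)+\log P_{2t}\big(e^{-k\beta^-}\big)(z)+kP_t\beta^-(x_1)\\
&\le\Ent(\rho)-k\beta^-(z)+2k^2t+k(s-2kt)+3Nkt/D.
\end{align*}
Since $kt\le D$, the claim follows from \eqref{entropy}.
\end{proof}

Comparing the two propositions we recover the volume comparison of \cite{CN,Deng}.

\begin{corollary}\label{cor:vol}
For $|s_1|,|s_2|\le D/2$ and $r>0$ we have $V(\gamma(s_1),r)\approx V(\gamma(s_2),r)$. Consequently, if $(x,y)$ is $(\delta d,\delta d)$-extendable along a geodesic, then $V(z,r)\stackrel{N,\delta}{\approx}V(x,r)$ for all $r>0$ and all points $z$ of this geodesic between $x$ and $y$.
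\end{corollary}

\begin{proof}
Let $s_1<s_2$. Put $\ell=2(s_2-s_1)/3$, $s=s_1+\ell$, $t=r^2$ and $k=\ell/2t$. Then $s+\ell\le D$, and the midpoint of $\gamma(s)$ and $\gamma(s+\ell)$ is $\gamma(s_2)$. Propositions \ref{prop:lower} and \ref{prop:point} give
\[
\frac{c}{V(\gamma(s_2),r)}\le e^{\ell^2/4t}p(t,\gamma(s),\gamma(s+\ell))\le\frac{C}{V(\gamma(s_1),r)}.
\]
The opposite inequality is obtained by reversing $\gamma$. For the second claim, take $D=\delta d/2$ and go from $x$ to $z$ in steps of length at most $D/2$.
\end{proof}

\section{Estimates for arbitrary pairs of points}\label{sec:all}

\subsection{Upper and lower bounds}
For $d^2\le t$ we have $\lambda_a\approx\lambda_b\approx1$, and both \eqref{main} and \eqref{powers} follow from \eqref{LY} and \eqref{BG}. We therefore consider $d^2>t$.

\begin{proposition}\label{prop:upper}
The upper bound in \eqref{main} holds whenever $d^2>t$.
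\end{proposition}

\begin{proof}
Let $\gamma:[-a,d+b]\to X$ be the extended geodesic. We put
\[
k=\frac{d}{2t},\qquad h_a=\frac{a}{4k}+\frac1{k^2},\qquad h_b=\frac{b}{4k}+\frac1{k^2},\qquad T=t+h_a+h_b.
\]
Then $h_a\approx\lambda_a^2t$ and $h_a\le5t$, and the same holds for $h_b$. Let $x_1=\gamma(-a/2)$, $y_1=\gamma(d+b/2)$, $\mu=p^{x_1}_{h_a}$ and $\nu=p_{h_b}^{y_1}$. We apply \eqref{avH} in each space variable. Since $(a/2)^2/4h_a\le ka/4$, we get
\begin{equation}\label{up1}
\log p(t,x,y)\le\iint\mu(z)\nu(w)\log p(T,z,w)+\frac{k(a+b)}4+C.
\end{equation}
Let $\varphi=d(\gamma(-a),\cdot)$. By \eqref{moment},
\[
\int\varphi\mu\le\Big(\frac{a^2}4+2Nh_a\Big)^{1/2}\le\frac a2+\frac Ck,
\qquad
\int d(\gamma(d+b),\cdot)\,\nu\le\frac b2+\frac Ck .
\]
The triangle inequality gives $\varphi\ge a+b+d-d(\gamma(d+b),\cdot)$. Hence
\[
\int\varphi\nu-\int\varphi\mu\ge d+\frac{a+b}2-\frac Ck .
\]
Jensen's inequality now turns \eqref{up1} into
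\begin{equation}\label{up2}
p(t,x,y)\le Ce^{-kd-k(a+b)/4}\,I,\qquad I=\iint p(T,z,w)\,e^{k(\varphi(w)-\varphi(z))}\mu(z)\nu(w).
\end{equation}

To estimate $I$ we cut $X$ into the slabs $E_i=\{i\le k\varphi<i+1\}$. The number $r=(j-i-1)/k$ does not exceed $\dist(E_i,E_j)$, and $k(\varphi(w)-\varphi(z))\le kr+2$ on $E_i\times E_j$. Thus \eqref{wave} gives
\[
I\le\frac{Ce^{k^2T}}{k\sqrt t}\sum_i\|\mu 1_{E_i}\|_2\sum_j\|\nu 1_{E_j}\|_2 .
\]
We have $\dist(x_1,E_i)\ge(|i-k\varphi(x_1)|-1)/k$ and $k\sqrt{h_a}\ge1$. By the Cauchy--Schwarz inequality and \eqref{LY},
\[
\Big(\sum_i\|\mu 1_{E_i}\|_2\Big)^2\le\sum_i\sup_{E_i}\mu\le\frac{C}{V(x_1,\sqrt{h_a})}\sum_ie^{-\dist(x_1,E_i)^2/5h_a}\le\frac{Ck\sqrt{h_a}}{V(x_1,\sqrt{h_a})}.
\]
The same bound holds for $\nu$. Finally $k^2T=k^2t+k(a+b)/4+2$ and $k^2t-kd=-d^2/4t$. So \eqref{up2} becomes
\[
p(t,x,y)\le\frac{Ce^{-d^2/4t}}{\sqrt t}\bigg(\frac{\sqrt{h_a}}{V(x_1,\sqrt{h_a})}\,\frac{\sqrt{h_b}}{V(y_1,\sqrt{h_b})}\bigg)^{1/2}.
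\]
The pair $(x_1,x)$ is $(a/2,a/2)$-extendable. By Corollary \ref{cor:vol} we may replace $x_1$ by $x$, and likewise $y_1$ by $y$.
\end{proof}

Propositions \ref{prop:lower} and \ref{prop:upper} prove \eqref{main}. If $a=b=\delta d$, then $\sqrt\delta\le\lambda_a\le1$. By Corollary \ref{cor:vol} and \eqref{BG}, all the volumes in \eqref{main} are then comparable with $V(x,\sqrt t)$, where $x_*$ is taken on the extended geodesic. This gives \eqref{exact} and completes the proof of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:powers}
The inequalities \eqref{powers} hold whenever $d^2>t$.
\end{proposition}

\begin{proof}
Let $z$ be the point at distance $\sqrt t$ from $x$ on a geodesic from $x$ to $y$. Let $z_*$ be a midpoint of $x$ and $z$, and put $t_1=t^{3/2}/d<t$. By \eqref{linear}, $V(z_*,\sqrt{t_1})\le C(t_1/t)^{1/2}V(x,\sqrt t)$. Hence \eqref{harnack} and Proposition \ref{prop:lower} give
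\begin{align*}
p(t,x,y)&\ge\Big(\frac{t_1}t\Big)^{N/2}p(t_1,x,z)\exp\Big(-\frac{(d-\sqrt t)^2}{4(t-t_1)}\Big)\\
&\ge\frac{c\,(t_1/t)^{(N-1)/2}}{V(x,\sqrt t)}\exp\Big(-\frac{t}{4t_1}-\frac{(d-\sqrt t)^2}{4(t-t_1)}\Big).
\end{align*}
The last exponent equals $-d^2/4t$, and $t_1/t=(d^2/t)^{-1/2}$. This is the lower bound.

For the upper bound we use \eqref{main} with $a=b=0$, so that $\lambda=\lambda_0\approx\sqrt t/d$. By \eqref{BG} and \eqref{linear},
\[
V(x,\lambda\sqrt t)\ge\lambda^NV(x,\sqrt t),\qquad V(y,\lambda\sqrt t)\ge c\lambda^{2N}V(x,d)\ge c\lambda^{2N-1}V(x,\sqrt t).
\]
Thus the right-hand side of \eqref{main} is at most $C\lambda^{-3(N-1)/2}/V(x,\sqrt t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:most}]
Let $Z=\{(x,y):d(o,x)\le R,\ d(x,y)\le R\}$. Contract the second point of each pair towards the first with ratio $1-\delta$, along all possible geodesics. Then contract the first point towards the second with the same ratio. The resulting compact set $Z_1$ consists of $(\delta d,\delta d)$-extendable pairs. By \eqref{MCP} and Fubini's theorem, $\m^{\otimes2}(Z_1)\ge(1-\delta)^{2N}\m^{\otimes2}(Z)$.

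Both $Z$ and $Z_1$ lie in $Z_2=\{d(o,x)\le(1+\delta)R,\ d(x,y)\le R\}$. By \eqref{BG}, we have $\m^{\otimes2}(Z)\le CV(o,R)^2$ and $\m^{\otimes2}(Z_2\setminus Z)\le C\delta V(o,R)^2$. Therefore
\[
\m^{\otimes2}(Z\setminus Z_1)\le\m^{\otimes2}(Z_2)-\m^{\otimes2}(Z_1)\le C\delta V(o,R)^2.\qedhere
\]
\end{proof}

\subsection{Sharpness}\label{sec:sharp}
An interval with the measure $f^{N-1}dr$, where $f\ge0$ is concave, is an $\RCD(0,N)$ space. Two such intervals show that the powers in \eqref{powers} are optimal.

Take first $f(r)=r$ on $[0,\infty)$. The heat kernel is the Bessel kernel
\[
p(t,x,y)=\frac{(xy)^{1-N/2}}{2t}e^{-(x^2+y^2)/4t}I_{N/2-1}\Big(\frac{xy}{2t}\Big)\approx\frac{e^{-d^2/4t}}{\sqrt t\,(t+xy)^{(N-1)/2}}.
\]
For $t=x=1$ and $y\to\infty$ it is comparable with the lower bound in \eqref{powers}.

Next take $f(r)=\min\{r,(L-r)/(L-1)\}$ on $[0,L]$, with $L\ge4$. For small $r$ we have $V(0,r)=r^N/N$ and $V(L,r)=r^N(L-1)^{1-N}/N$. Use \eqref{LY} on the diagonal and let the earlier time in \eqref{harnack} tend to zero. This gives
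\[
p(\tau,0,z)\ge c\tau^{-N/2}e^{-z^2/4\tau},\qquad p(1-\tau,z,L)\ge cL^{N-1}e^{-(L-z)^2/4(1-\tau)}.
\]
Put $\tau=1/L$ and integrate the product over $1-L^{-1/2}\le z\le1$. On this interval $f\ge1/2$, and the sum of the two exponents is $-L^2/4+O(1)$. Hence $e^{L^2/4}p(1,0,L)\ge cL^{3(N-1)/2}$. Since $V(0,1)=1/N$, the upper bound in \eqref{powers} is attained.

Let now $N\ge2$ be an integer. Let $f_\varepsilon$ be a concave smoothing, near its corners, of $\min\{r,L-r,\varepsilon(f+\varepsilon)\}$, where the term $L-r$ is omitted in the first example. The metrics $dr^2+f_\varepsilon^2g_{S^{N-1}}$ are smooth and complete and have nonnegative curvature. After normalization of the measure they converge to the above intervals as $\varepsilon\to0$. Volumes of balls and heat kernels converge as well \cite{AHT}. So an estimate with a better power, valid on all manifolds, would pass to these intervals. Together with Proposition \ref{prop:powers} this proves Theorem \ref{thm:powers}.

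We turn to \eqref{main}. On the unit sphere $S^N$ take $a=b=d\wedge\frac{\pi-d}2$. For $t\le1$ the right-hand side of \eqref{main} is comparable with $t^{-N/2}(t+\pi-d)^{-(N-1)/2}$, which is the true order by \cite{NSS}. On the flat torus $(\R/2\pi\mathbf Z)^N$, take two points at the same distance $d$ on a coordinate circle. They admit the same extensions as on the sphere, and the balls have comparable volumes. But here the true order is $t^{-N/2}$, the left-hand side of \eqref{main}. Thus neither side of \eqref{main} can be improved in terms of these data.

Finally, let $p_1^{(\mu)}$ be the transition density of the Bessel process of index $\mu>0$ killed at $1$, as in \cite{BM}. Put $h(r)=1-r^{-2\mu}$ and $\omega(r)=h(r)^2r^{2\mu+1}$. The function $\omega^{1/(2\mu+3)}$ is concave, so $([1,\infty),\omega\,dr)$ is an $\RCD(0,2\mu+4)$ space. Its heat kernel is $p_1^{(\mu)}(2t,x,y)/(h(x)h(y)y^{2\mu+1})$, and the main theorem of \cite{BM} reads
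\[
e^{d^2/4t}p(t,x,y)\approx t^{-1/2}\big(t+(x-1)(y-1)\big)^{-1}(t+xy)^{1/2-\mu}.
\]
For $x<y$ take $a=d\wedge(x-1)$ and $b=d$. We have $V(r,\varrho)\approx\varrho\,\omega(r+\varrho)$ and $\omega(r)\approx(r-1)^2r^{2\mu-1}$. Moreover,
\[
(x-j+\lambda_a\sqrt t)(y-j+\sqrt t)\approx t+(x-j)(y-j),\qquad j=0,1.
\]
So the right-hand side of \eqref{main} has exactly the order found in \cite{BM}, in the whole range of $t,x,y$.

\section{Asymptotic behaviour}\label{sec:asym}

\subsection{Asymptotics uniform in time}
We return to the notation of Section \ref{sec:barrier}. An exponential tilt moves the heat kernel along the geodesic and almost preserves its shape.

\begin{proposition}\label{prop:shift}
Let $k,t>0$, and suppose that $s$ and $s+2kt$ belong to $[-D,D]$. Let $\beta$ be $\beta^+$ or $\beta^-$. Then
\[
\Big\|p_t^{\gamma(s)}e^{k(\beta-s)-k^2t}-p_t^{\gamma(s+2kt)}\Big\|_1\le C\sqrt{kt/D}.
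\]
\end{proposition}

\begin{proof}
Denote the two functions by $f$ and $\rho$, and put $\eta=Nkt/D\le N$. Since $\beta\le\beta^+$, \eqref{expb} gives $\int f\le e^\eta$. By \eqref{logH} and \eqref{meanb},
\[
H(\rho|f)=H\big(\rho\,\big|\,p_t^{\gamma(s)}\big)-k\big(P_t\beta(\gamma(s+2kt))-s\big)+k^2t\le k^2t-(2k^2t-\eta)+k^2t=\eta.
\]
Jensen's inequality gives $\int\sqrt{f\rho}\ge e^{-\eta/2}$. Hence $\|\sqrt f-\sqrt\rho\|_2^2\le e^\eta+1-2e^{-\eta/2}\le C\eta$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
If $d>L/24$, the claim follows from \eqref{exact} and \eqref{LY}. Otherwise we parametrize the extended geodesic so that $\gamma(0)=x$, and we put $D=L/2$. Let $-D/6\le s_1<s_2\le D/6$ and $\sigma\in[1/3,2/3]$. Put $\ell=s_2-s_1$, $k=\ell/2t$, $z=\gamma(s_1+\sigma\ell)$ and
\[
f=p_{\sigma t}^{\gamma(s_1)}e^{k(\beta^--s_1)-k^2\sigma t},\qquad g=p_{(1-\sigma)t}^{\gamma(s_2)}e^{k(s_2-\beta^-)-k^2(1-\sigma)t}.
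\]
Then $\int fg=e^{\ell^2/4t}p(t,\gamma(s_1),\gamma(s_2))$. Proposition \ref{prop:shift}, applied to $\gamma$ and to the reversed geodesic, gives
\[
\|f-p^z_{\sigma t}\|_1+\|g-p^z_{(1-\sigma)t}\|_1\le C\sqrt{\ell/D}.
\]
By Proposition \ref{prop:point}, Corollary \ref{cor:vol} and \eqref{LY}, both $f$ and $p^z_{(1-\sigma)t}$ are bounded by $C/V(x,\sqrt t)\le Cp(t,x,x)$. Writing
\[
\int fg-p(t,z,z)=\int f\,\big(g-p^z_{(1-\sigma)t}\big)+\int\big(f-p^z_{\sigma t}\big)\,p^z_{(1-\sigma)t},
\]
we obtain
\[
\big|e^{\ell^2/4t}p(t,\gamma(s_1),\gamma(s_2))-p(t,z,z)\big|\le C\sqrt{\ell/D}\;p(t,x,x).
\]
The choice $(s_1,s_2,\sigma)=(0,d,\frac12)$ compares $e^{d^2/4t}p(t,x,y)$ with $p(t,x_*,x_*)$, where $x_*=\gamma(d/2)$. The choices $(-d,2d,\frac12)$ and $(-d,2d,\frac13)$ compare $p(t,x_*,x_*)$ with $p(t,x,x)$.
\end{proof}

Proposition \ref{prop:shift} also gives a short proof of Deng's theorem \cite{Deng}, which we need below. Entropy was first used to exclude branching, for almost all geodesics of a transport plan, in \cite{RS}.

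\begin{corollary}\label{cor:branch}
Two geodesics defined on the same interval which agree on an initial segment are equal.
\end{corollary}

\begin{proof}
Suppose not. Then for some $D>0$ there are geodesics $\gamma,\gamma'$ on $[-2D,2D]$ which agree on $[-2D,0]$ and satisfy $\gamma(\ell)\ne\gamma'(\ell)$ for arbitrarily small $\ell>0$. They define the same function $\beta^+$. Proposition \ref{prop:shift} with $s=0$ and $k=\ell/2t$ gives
\[
\big\|p_t^{\gamma(\ell)}-p_t^{\gamma'(\ell)}\big\|_1\le C\sqrt{\ell/D},\qquad t>0.
\]
If $\gamma(\ell)\neq\gamma'(\ell)$, the left-hand side tends to $2$ as $t\to0$. For small $\ell$ this is a contradiction.
\end{proof}

\subsection{The short-time limit}\label{sec:limit}
By \cite{AHT,BS}, for almost every $x$ the density $\vartheta(x)$ exists and $(4\pi t)^{n/2}p(t,x,x)\to1/\vartheta(x)$ as $t\to0$. By Corollary \ref{cor:most} and Fubini's theorem, for almost every $x$ the compact sets
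\[
E=E_\varepsilon=\{y:\ \varepsilon\le d(x,y)\le1/\varepsilon,\ (x,y)\text{ is }(\varepsilon,\varepsilon)\text{-extendable}\},\qquad 0<\varepsilon<1,
\]
cover $X$ up to a null set. We fix such an $x$ and an $\varepsilon$. In this subsection constants may depend on both, and $\delta\le\varepsilon^2/5$ is small.

By Corollary \ref{cor:branch}, the geodesic from $x$ to a point of $\bigcup_\varepsilon E_\varepsilon$ is unique, and the maps $c_\sigma$, $0<\sigma\le1$, are injective on this set. They are continuous on $E$. By \eqref{MCP}, the image of $\m$ under $c_\sigma$ has a density $\varrho_\sigma\le\sigma^{-N}$. We define $J_\sigma=1/(\varrho_\sigma\circ c_\sigma)$. This function is finite almost everywhere, and
\begin{equation}\label{jac}
\m(c_\sigma A)=\int_AJ_\sigma
\end{equation}
for every compact $A\subset E$ on which it is finite. Put
\[
u_t=(4\pi t)^{n/2}e^{d(x,\cdot)^2/4t}p_t^x,\qquad W_\delta=(\delta^{-n}J_\delta)^{1/2}/\vartheta(x).
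\]
By \eqref{exact}, $c\le u_t\le C$ on $E$ for $t\le1$. By Theorem \ref{thm:asym},
\begin{equation}\label{initial}
\limsup_{t\to0}\ \sup_{c_\delta E}\big|\log(\vartheta(x)u_t)\big|\le C\sqrt\delta .
\end{equation}
The next two propositions carry this information from $c_\delta E$ to $E$. In both, $A\subset E$ is a compact set of positive measure on which $J_\delta$ is finite.

\begin{proposition}\label{prop:liminf}
We have
\[
\liminf_{t\to0}\int_A\log u_t\ge\int_A\log W_\delta-C\sqrt\delta\,\m(A).
\]
\end{proposition}

\begin{proof}
Let $\rho_1=1_A/\m(A)$. Let $\rho_\sigma$ be the density of the image of $\rho_1\m$ under $c_\sigma$, and put $e(\sigma)=\Ent(\rho_\sigma)$. These densities are bounded and compactly supported, and they form a Wasserstein geodesic. On an $\RCD(0,N)$ space the entropy is convex along all such geodesics and is lower semicontinuous \cite{EKS}. So $e$ is absolutely continuous on $[\delta,1]$. By injectivity of $c_\delta$,
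\begin{equation}\label{entJ}
e(1)-e(\delta)=\int\rho_1\log J_\delta .
\end{equation}
Fix $M\ge1$ and put
\[
\sigma_j=\delta+\frac{j(1-\delta)}{2M},\qquad s=\frac{(1-\delta)t}{2M},\qquad w=\frac{1-\delta}{2M}\int\rho_1\frac{d(x,\cdot)^2}{4t}.
\]
Thus $w$ is the mean of $d(c_{\sigma_j}y,c_{\sigma_{j+1}}y)^2/4s$ with respect to $\rho_1$.

For even $j<2M$, let $\rho,\rho',\rho''$ be the densities at $\sigma_j,\sigma_{j+1},\sigma_{j+2}$. Let $f=p^x_{\sigma_jt}$ and $G=P_s\rho'/P_sf$. Then $\int fP_sG=1$. By \eqref{logH} and \eqref{jensen},
\[
\Ent(P_s\rho')-\int P_s\rho'\,\log P_sf=\int\rho'\,P_s(\log G)\le\int\rho\log P_sG+w\le H(\rho|f)+w.
\]
Another application of \eqref{logH} gives $\int\rho''\log P_{2s}f\ge\int P_s\rho'\,\log P_sf-w$. Hence
\[
\int\rho''\log p^x_{\sigma_{j+2}t}\ge\int\rho\log p^x_{\sigma_jt}+\Ent(P_s\rho')-e(\sigma_j)-2w .
\]
We add these inequalities and pass from $p$ to $u$. The total cost $2Mw$ cancels the Gaussian factors exactly, and we are left with
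\[
\int\rho_1\log u_t\ge\int\rho_\delta\log u_{\delta t}-\frac n2\log\delta+\sum_{j\text{ even}}\big(\Ent(P_s\rho_{\sigma_{j+1}})-e(\sigma_j)\big).
\]
As $t\to0$, the lower limit of the sum is at least $\sum_{j\text{ even}}(e(\sigma_{j+1})-e(\sigma_j))$, by lower semicontinuity. This is the integral of $e'$ over every second interval of the partition. As $M\to\infty$ it tends to $(e(1)-e(\delta))/2$. Now \eqref{initial} and \eqref{entJ} give the claim.
\end{proof}

\begin{proposition}\label{prop:limsup}
We have
\[
\limsup_{t\to0}\int_Au_t^2\le e^{C\sqrt\delta}\int_AW_\delta^2.
\]
\end{proposition}

\begin{proof}
For $0<\tau<t\le1$ let
\[
\xi_\tau(z)=\max_{y\in A}\Big(\frac{d(x,y)^2}{4t}-\frac{d(z,y)^2}{4(t-\tau)}\Big).
\]
If the maximum is taken over a finite subset of $A$, then $\partial_\tau\xi+|\nabla\xi|^2\le0$ almost everywhere, and $e^{2\xi}$ is bounded and Lipschitz. With $v=p_\tau^x$, integration by parts gives
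\[
\frac{d}{d\tau}\int v^2e^{2\xi}\le-2\int|\nabla v+v\nabla\xi|^2e^{2\xi}\le0 .
\]
This is the integral maximum principle of \cite{Gr}. By monotone convergence, $\int v^2e^{2\xi}$ is nonincreasing for the set $A$ itself. On $A$ we have $\xi_\tau\ge d(x,\cdot)^2/4t$. Comparing the times $\tau\to t$ and $\tau=\delta t$ we get
\begin{equation}\label{Ft}
\int_Au_t^2\le\delta^{-n}\int F_t^2,\qquad F_t=(4\pi\tau)^{n/2}p_\tau^x\,e^{\xi_\tau},\quad\tau=\delta t .
\end{equation}

We claim that $F_t\le C$. Fix $y\in A$ and put $d=d(x,y)$ and $k=d/2t$. We use the geodesic through $\gamma(0)=x$ which ends at $y$, with $L_-=\varepsilon$, $L_+=d$ and $D=\varepsilon/2$. Then $2k\tau=\delta d\le D/2$. If $d(z,y)\ge D$, Proposition \ref{prop:point} and Corollary \ref{cor:vol} give
\[
V(x,\sqrt\tau)\,p(\tau,x,z)\le C\exp\big(k^2\tau-kd+kd(z,y)\big)\le C\exp\Big(-\frac{d^2}{4t}+\frac{d(z,y)^2}{4(t-\tau)}\Big).
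\]
In the last step we used $kd(z,y)\le k^2(t-\tau)+d(z,y)^2/4(t-\tau)$. If $d(z,y)<D$, then $d(x,z)\ge d/2$, and the resulting bound follows from \eqref{LY} because $\delta\le1/5$. Since $V(x,\sqrt\tau)\ge c\tau^{n/2}$, the claim is proved. Outside a large ball we also have $F_t\le Ce^{\xi_\tau}\le Ce^{-d(x,\cdot)^2/8}$. So the functions $F_t^2$ have a common integrable majorant.

Next, $F_t=u_{\delta t}e^{-g/t}$, where
\[
g(z)=\frac14\min_{y\in A}\Big(\frac{d(x,z)^2}{\delta}+\frac{d(z,y)^2}{1-\delta}-d(x,y)^2\Big)\ge0 .
\]
The function $g$ vanishes exactly on $c_\delta A$. By Theorem \ref{thm:powers}, $u_{\delta t}(z)$ grows at most like a power of $1/t$. Hence $F_t\to0$ outside $c_\delta A$. On $c_\delta A$ we use \eqref{initial}. Fatou's lemma and \eqref{Ft} give
\[
\limsup_{t\to0}\int_Au_t^2\le e^{C\sqrt\delta}\vartheta(x)^{-2}\delta^{-n}\m(c_\delta A),
\]
and \eqref{jac} finishes the proof.
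\end{proof}

Theorem \ref{thm:limit} for $K=0$ now follows by a weak compactness argument. Take any sequence $t\to0$. Along a subsequence, $\log u_t\to l$ and $u_t^2\to q$ in the weak$^*$ topology of $L^\infty(E)$. The function
\[
\Phi_t=u_t^2/q-1-\log(u_t^2/q)
\]
is nonnegative and converges weakly to $\log q-2l$. Hence $e^{2l}\le q$. Since the set $A$ in Propositions \ref{prop:liminf} and \ref{prop:limsup} is arbitrary, we get
\[
e^{-C\sqrt\delta}W_\delta\le e^l\le\sqrt q\le e^{C\sqrt\delta}W_\delta\qquad\text{a.e. on }E .
\]
Therefore $e^l=\sqrt q$, and $W_\delta\to\sqrt q$ in $L^\infty(E)$ as $\delta\to0$. In particular $q$ does not depend on the sequence. Moreover $\int_E\Phi_t\to0$, so $u_t\to\sqrt q$ in measure on $E$. It remains to let $\varepsilon\to0$.

\section{Negative curvature bounds}\label{sec:K}

Let $X$ be an $\RCD(K,N)$ space with $K<0$, and fix $R_0\ge1$. We now allow the constants to depend on $N$, $K$ and $R_0$.

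\begin{proposition}
The estimates in Theorems \ref{thm:main}--\ref{thm:asym} and Corollary \ref{cor:most} hold for $t,d,L,R\le R_0$. Theorem \ref{thm:limit} holds without change.
\end{proposition}

\begin{proof}
All times, radii and lengths of geodesics in the proofs are bounded in terms of $R_0$, or in terms of $\varepsilon$ in Section \ref{sec:limit}. In this range the sources cited in Section \ref{sec:prelim} give the following versions of our tools.

(i) The bounds \eqref{LY} hold for all $x,y$, and \eqref{wave} is unchanged. The right-hand side of \eqref{BG} acquires a factor $e^{C(R-r)}$, and that of \eqref{MCP} a factor $e^{-C(1-\sigma)}$. Large balls grow at most exponentially, and the entropy is semiconvex along Wasserstein geodesics. These changes affect only constants.

(ii) We have $\Delta d(o,\cdot)^2\le2N+Cd(o,\cdot)$. Hence \eqref{moment} and Lemma \ref{lem:barrier} hold with a larger constant in place of $N$.

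(iii) The right-hand sides in \eqref{logH} increase by at most $|K|d(x,y)^2/2$. This costs a constant factor in Proposition \ref{prop:lower}. In Proposition \ref{prop:shift} it adds $C(kt)^2\le Ckt/D$ to $\eta$. In Proposition \ref{prop:liminf} it adds $C/M^2$ to each of the $2M$ steps, and the total vanishes as $M\to\infty$.

(iv) The inequality \eqref{harnack} holds with an extra constant factor and with the exponent $(1+C(t+s))\,d(x,y)^2/4s$. So the right-hand side of \eqref{avH} increases by $Ctd(x,x_1)^2/s+C$. This is at most $CD^2+C$ in Proposition \ref{prop:point}. In Proposition \ref{prop:upper} it is bounded because $ta^2/h_a\le2ad$ and $tb^2/h_b\le 2bd$. In Proposition \ref{prop:powers} the extra term is $Ct(d-\sqrt t)^2/(t-t_1)\le Cd^2$.

No other step uses the curvature bound.
\end{proof}

\end{document}
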